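\documentclass[12pt]{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Width of Engel words]{On the width of Engel words in finite and profinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A word $w$ has width at most $f$ in a group $G$ if each element of the verbal subgroup $w(G)$ is a product of $f$ values of $w^{\pm1}$. We prove that the width of the $n$th Engel word in a $d$-generator finite group is bounded in terms of $n$ and $d$ only. Equivalently, the subgroup generated algebraically by the values of an Engel word is closed in every finitely generated profinite group. The same is shown for a larger family of words, containing all semigroup laws. As a consequence, we determine exactly which iterated commutators have this property.
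\end{abstract}
\maketitle

\section{Introduction}

By a word we mean a nontrivial element $w$ of the free group $F$ on variables $x_1,\dots,x_k$. For a group $G$, let $G_w$ be the set of $w$-values $w(g_1,\dots,g_k)^{\pm1}$, where $g_i\in G$, and let $w(G)$ be the subgroup generated by $G_w$. Here generation is meant algebraically, even when $G$ is a topological group. The word $w$ has width at most $f$ in $G$ if every element of $w(G)$ is a product of $f$ elements of $G_w$. In a profinite group $G$ the width of $w$ is finite precisely when $w(G)$ is closed.

It is a well-known problem to determine the words $w$ such that $w(G)$ is closed in every finitely generated profinite group $G$ (see Segal \cite{Segal} and Nikolov \cite[Question 13]{survey}). These are the words which, for each $d$, have bounded width in $d$-generator finite groups. Nikolov and Segal proved that the lower central words $[x_1,\dots,x_k]$ have this property \cite{ns1}, and so do the non-commutator words, that is, the words outside $F'$ \cite{ns2}. In the other direction, Roman'kov \cite{romankov} showed that the property fails for $[[x_1,x_2],[x_3,x_4]]$. Jaikin-Zapirain \cite{jaikin} solved the problem for pro-$p$ groups: $w(G)$ is closed in all finitely generated pro-$p$ groups $G$ if and only if $w\notin F''(F')^p$.

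Accordingly, $w$ is called a $J$-word if $w\notin F''(F')^p$ for every prime $p$, and the question is whether this necessary condition is sufficient. Segal \cite{Segal} showed that it is sufficient when $G$ is soluble. In \cite[Section 4]{survey} the Engel words are singled out as the next case to be decided. They are defined by $[y,{}_1x]=[y,x]$ and $[y,{}_{n+1}x]=[[y,{}_nx],x]$. Our first result settles this case.

\begin{theorem}\label{engel}
Let $n$ and $d$ be positive integers and let $w=[y,{}_nx]$. There is a number $f=f(n,d)$ such that $w$ has width at most $f$ in every $d$-generator finite or profinite group. In particular, $w(G)$ is closed in every finitely generated profinite group $G$.
\end{theorem}

The method applies to many other words. Let $F(x,y)$ be the free group on $x$ and $y$. The conjugates $y_i=y^{x^i}$, where $i\in\Z$, freely generate the normal closure of $y$. Let us say that a word $w$ is \emph{monic} if the verbal subgroup $w(F(x,y))$ contains an element $v(y_0,\dots,y_m)$ in which the last letter $y_m$ has exponent sum $1$.

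\begin{theorem}\label{monic}
Let $w$ be a monic word and $d$ a positive integer. There is a number $f=f(w,d)$ such that $w$ has width at most $f$ in every $d$-generator finite or profinite group. In particular, $w(G)$ is closed in every finitely generated profinite group $G$.
\end{theorem}

We will see in Lemma \ref{examples} that the following words are monic: the non-commutator words, the words $u_1^{-1}u_2$ defining semigroup laws, and the left-normed commutators
$$[x_{i_1}^{e_1},x_{i_2}^{e_2},\dots,x_{i_r}^{e_r}],\qquad i_1\neq i_2,\quad e_1\cdots e_r\neq0,$$
in which the variables may be repeated. Thus the family contains the words of Nikolov and Segal mentioned above (whose results are used in the proof), as well as the Engel words.

By an \emph{iterated commutator} we mean a member of the smallest subset of $F$ that contains all powers of the variables and is closed under taking commutators. For such words we obtain a complete answer to the problem.

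\begin{corollary}\label{classification}
Let $w\neq1$ be an iterated commutator. Then $w(G)$ is closed in every finitely generated profinite group $G$ if and only if $w\notin F''$.
\end{corollary}

Every monic word is a $J$-word. We do not know whether the converse holds, and the problem for arbitrary $J$-words is not solved here. Our proofs depend on the classification of finite simple groups and give no explicit value for $f$.

Parts of the proof resemble the work of Azevedo and Shumyatsky \cite{as} on a different question, the finiteness of verbal subgroups. Building on \cite{dms}, they write a word of Engel type as a word in finitely many conjugates, show that these conjugates generate an almost nilpotent subgroup, and finish with the substitution $x_i\mapsto x_i^s$, which induces the $s^j$th power on the $j$th lower central factor. We adapt this substitution to reprove a known result, Lemma \ref{vnilpotent}. Our main argument concerns the abstract group $G/w(G)$. The obstacle is that this group is not known in advance to be residually finite, so the structure theory of finite Engel groups does not apply to it. For $n\leq4$ this is harmless, since all $4$-Engel groups are locally nilpotent \cite{hvl}, but no such theorem is available in general. The obstacle is removed by Proposition \ref{graded}: an abstract quotient of a profinite group that satisfies a law is locally graded. This is derived from a theorem in \cite{ns3}. The idea of using that theorem to study finitely generated perfect subgroups is due to Nikolov, Schneider and Thom \cite{nst}, who applied it to metric approximations of groups.

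\section{Preliminary Results}

Subgroups and quotients of profinite groups are abstract ones unless stated otherwise, and a bar over a subgroup denotes its closure. The only exception is that the terms ``finitely generated profinite group'' and ``$d$-generator profinite group'' have their usual topological meaning. We write $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$. The subgroup generated by the $e$th powers in $G$ is $G^e$, and $\gamma_j(G)$ is the $j$th term of the lower central series. For a subset $S$ of a group $D$, we denote by $\langle S^D\rangle$ the normal closure of $S$ in $D$ and by $S^{*f}$ the set of products of $f$ elements of $S$. A group $G$ satisfies $w$ if $w(G)=1$.

A group is \emph{locally graded} if each of its nontrivial finitely generated subgroups has a nontrivial finite quotient. The \emph{finite residual} of a group is the intersection of its subgroups of finite index. We use freely that finitely generated virtually nilpotent groups are residually finite and virtually torsion-free, and that polycyclic groups are finitely presented.

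The first lemma is an application of the Baire Category Theorem due to Hartley \cite{hartley} (see also \cite[Section 1]{ns1}).

\begin{lemma}\label{baire}
Let $G$ be a profinite group and $w$ a word. Then $w(G)$ is closed if and only if $w$ has finite width in $G$.
\end{lemma}

The next lemma combines \cite[Theorem 1.4]{ns1} and \cite[Theorem 3]{ns2}.

\begin{lemma}\label{closed}
Let $G$ be a finitely generated profinite group. For all positive integers $j$ and $e$, the subgroup $\gamma_j(G)$ is closed and the subgroup $G^e$ is open.
\end{lemma}

For a profinite group $G$, let $G_0$ be the intersection of the open normal subgroups $T$ such that $G/T$ is almost simple, with $G_0=G$ if there are none. Part (b) below is contained in \cite[Theorem 1.7]{ns3}, and part (a) is recorded after Theorem 1.5 of the same paper.

\begin{lemma}\label{key}
Let $G$ be a finitely generated profinite group.
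\begin{enumerate}
\item[(a)] The group $G/G_0$ is an extension of a Cartesian product of nonabelian finite simple groups by a soluble group.
\item[(b)] Let $Y=Y^{-1}$ be a finite subset of $G$ such that $G_0\overline{\langle Y\rangle}=\overline{G'\langle Y\rangle}=G$. Then every element of $[G_0,G]$ is a product of finitely many commutators $[h,y]$ with $h\in G_0$ and $y\in Y$.
\end{enumerate}
\end{lemma}

We also need two facts on simple groups. The first follows from Jones \cite{jones} and the classification, and the second is due to Liebeck and Shalev \cite[Theorem 1.6]{ls}.

\begin{lemma}\label{simple}
For every word $w$ there is a positive integer $t$ with the following property. Let $S$ be a nonabelian finite simple group. If $w(S)=1$, then $|S|\leq t$. If $w(S)\neq1$, then $S=S_w^{*t}$.
\end{lemma}

The following is part of the dichotomy theorem of Burns and Medvedev \cite{bm}. Observe that the wreath product $C_p\wr\Z$ satisfies every word in $F''(F')^p$. Hence a word which is not a law in $C_p\wr\Z$ for any prime $p$ is a $J$-word.

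\begin{lemma}\label{dichotomy}
Let $w$ be a $J$-word. There are positive integers $c$ and $e$ such that $\gamma_{c+1}(G^e)=1$ for every finite group $G$ satisfying $w$. Moreover, every finitely generated residually finite group satisfying $w$ is virtually nilpotent.
\end{lemma}

We now turn to the power substitution. In \cite[Lemma 2.12]{as} it is applied in a nilpotent group. Our groups will only be virtually nilpotent, so we need a version relative to a subgroup of finite index.

\begin{lemma}\label{substitution}
Let $F$ be a free group and $H$ a normal subgroup of finite index $q$. For every integer $s\equiv1\pmod q$ there is an endomorphism $\sigma$ of $F$ such that
$$\sigma(u)\in u^{s^j}\gamma_{j+1}(H)\quad\text{for all } j\geq1 \text{ and } u\in\gamma_j(H).$$
\end{lemma}

\begin{proof}
Let $T$ be a transversal of $H$ in $F$, and let $\rho(g)\in T$ represent the coset $gH$. Define a map from $F$ to the abelian group $H/H'$ by
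$$\tau(g)=\prod_{r\in T}\rho(rg)^{-1}rg\,H'.$$
For $g,h\in F$ we have
$$\rho(rgh)^{-1}rgh=\bigl(\rho(rgh)^{-1}\rho(rg)h\bigr)\bigl(\rho(rg)^{-1}rg\bigr)^h.$$
Since $\rho(rg)$ runs over $T$ together with $r$, it follows that $\tau(gh)=\tau(g)^h\tau(h)$. Also $\tau(h)=h^qH'$ for $h\in H$.

Write $s=1+qi$. The map $g\mapsto g\,\tau(g)^i$ is a homomorphism from $F$ to $F/H'$ that takes each $h\in H$ to $h^sH'$. As $F$ is free, it lifts to an endomorphism $\sigma$ of $F$. Thus $\sigma$ maps $H$ into itself and induces the $s$th power on $H/H'$. The group $\gamma_j(H)/\gamma_{j+1}(H)$ is generated by the images of the commutators $[h_1,\dots,h_j]$, which depend multilinearly on $h_1H',\dots,h_jH'$. Therefore $\sigma$ induces the $s^j$th power on it.
\end{proof}

The next lemma is known. It follows from Roman'kov's theorem on virtually polycyclic groups \cite{romankov} (see also \cite{Segal}). We include a short proof based on Lemma \ref{substitution}.

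\begin{lemma}\label{vnilpotent}
Let $G$ be a finitely generated profinite group which is virtually nilpotent. Then $w(G)$ is closed for every word $w$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a finitely generated dense subgroup of $G$. It is a quotient of $F/\gamma_{c+1}(H)$ for some $c$, where $F$ is free of finite rank and $H$ is a normal subgroup of finite index $q$. Put $W=w(F)$ and $W_j=W\cap\gamma_j(H)$.

Fix $j\geq1$ and $u\in W_j$, say $u\in F_w^{*b}$. Let $P(i)=(1+qi)^j$. Endomorphisms of $F$ map $F_w$ into itself, so Lemma \ref{substitution} shows that
$$u^{\pm P(i)}\in F_w^{*b}\,W_{j+1}\quad\text{for all } i\in\Z.$$
The $(j-1)$th finite difference of $P$ has the form $j!\,q^j i+a$ with $a\in\Z$, and each of its values is a signed sum of $2^{j-1}$ values of $P$. Since $P(0)=1$, every integer is a signed sum of at most $l=2^{j-1}+j!\,q^j$ values of $P$. Hence all powers of $u$ lie in $F_w^{*bl}\,W_{j+1}$.

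The group $W_j/W_{j+1}$ embeds in $\gamma_j(H)/\gamma_{j+1}(H)$, so it is a product of finitely many cyclic groups. We conclude that $W_j\subseteq F_w^{*f_j}W_{j+1}$ for some $f_j$. As $W/W_1$ is finite, there is $f$ such that $W=F_w^{*f}W_{c+1}$. Thus $w(\Gamma)$ is contained in the compact set $G_w^{*f}$. By continuity the closure of $w(\Gamma)$ contains $w(G)$, whence $w(G)=G_w^{*f}$.
\end{proof}

\section{Proof of Theorem 1.1}

In view of Lemma \ref{vnilpotent}, it is enough to find inside $w(G)$ a closed normal subgroup with virtually nilpotent quotient. This requires information on the abstract group $G/w(G)$, which is supplied by the following proposition.

\begin{proposition}\label{graded}
Let $G$ be a profinite group and $N$ a normal subgroup of $G$, not necessarily closed. If $G/N$ satisfies a word $w$, then $G/N$ is locally graded.
\end{proposition}

\begin{proof}
Let $D=\langle g_1,\dots,g_r\rangle$ be a subgroup of $G$ such that $DN/N$ has no nontrivial finite quotients. We must show that $D\leq N$. Replacing $G$ by $\overline D$ and $N$ by $N\cap\overline D$, we can assume that $D$ is dense. In particular, $G$ is a finitely generated profinite group.

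We first observe that
\begin{equation}\label{absorb}
\text{if } N\leq M\trianglelefteq G \text{ and } G/M \text{ is (locally finite)-by-soluble, then } D\leq M.
\end{equation}
Indeed, $DM/M$ is finitely generated and has no nontrivial finite quotients. So it is perfect, and its image in any soluble group is trivial. It therefore lies in a locally finite subgroup of $G/M$. Hence it is finite, and so trivial.

By \eqref{absorb} we have $D\leq G'N$. We claim that also $D\leq G_0N$. According to Lemma \ref{key}(a), the group $G/G_0$ has a normal subgroup $V$, with soluble quotient, which is a Cartesian product of nonabelian finite simple groups. Write $V=V_1\times V_2$, where $V_1$ is the product of the factors satisfying $w$ and $V_2$ is the product of the others. Let $t$ be as in Lemma \ref{simple}. The factors of $V_1$ have order at most $t$, so $V_1$ is locally finite. In each factor of $V_2$ every element is a product of $t$ elements of the form $w(a_1,\dots,a_k)w(b_1,\dots,b_k)^{-1}$. Working coordinatewise, we see that the same holds in $V_2$. Since $w(G)\leq N$, it follows that $V_2\leq G_0N/G_0$. Thus $G/G_0N$ is (locally finite)-by-soluble, and the claim follows from \eqref{absorb}.

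For each $i$ we can now choose elements $y_i,z_i\in N$ such that $g_i\in G'y_i$ and $g_i\in G_0z_i$. Let $Y$ consist of these elements and their inverses. Both $G'\langle Y\rangle$ and $G_0\langle Y\rangle$ contain the dense subgroup $D$, so
$$G_0\overline{\langle Y\rangle}=\overline{G'\langle Y\rangle}=G.$$
Since $Y\subseteq N$, Lemma \ref{key}(b) gives $[G_0,G]\leq N$. Hence $G_0N/N$ is abelian. Its subgroup $DN/N$ is perfect, and therefore $D\leq N$.
\end{proof}

We can now reduce the question of width to one on abstract groups.

\begin{proposition}\label{criterion}
Let $w$ be a word such that every finitely generated locally graded group satisfying $w$ is virtually nilpotent. Then for each $d$ there is a number $f$ such that $w$ has width at most $f$ in every $d$-generator profinite group.
\end{proposition}

\begin{proof}
The groups $C_p\wr\Z$ are finitely generated and locally graded, but not virtually nilpotent. So none of them satisfies $w$, and $w$ is a $J$-word. Let $c$ and $e$ be as in Lemma \ref{dichotomy}.

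Let $G$ be the free profinite group of rank $d$. By Proposition \ref{graded} the group $G/w(G)$ is locally graded. Its finitely generated subgroups are therefore virtually nilpotent, and hence residually finite. By Lemma \ref{dichotomy} each of them satisfies the word $[x_1^e,\dots,x_{c+1}^e]$. Thus $G/w(G)$ satisfies this word too, which means that the subgroup $K=\gamma_{c+1}(G^e)$ is contained in $w(G)$.

By Lemma \ref{closed} the subgroup $G^e$ is open, so it is a finitely generated profinite group. A second application of that lemma shows that $K$ is closed. Now $G/K$ is a virtually nilpotent finitely generated profinite group, and Lemma \ref{vnilpotent} tells us that $w(G)/K=w(G/K)$ is closed in $G/K$. Hence $w(G)$ is closed in $G$. By Lemma \ref{baire} the word $w$ has finite width $f$ in $G$. Every $d$-generator profinite group is a quotient of $G$, so the same $f$ works for all of them.
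\end{proof}

It remains to check that Engel words satisfy the hypothesis of Proposition \ref{criterion}. This is a theorem of Kim and Rhemtulla \cite{kr}. We give the argument, since it is the model for the next section.

\begin{proof}[Proof of Theorem \ref{engel}]
The identity $[u,x]=u^{-1}u^x$ shows, by induction on $n$, that $w=[y,{}_nx]$ can be written as a word in $y,y^x,\dots,y^{x^n}$ in which the last letter occurs exactly once, with exponent $1$. Thus, if $a$ and $b$ are elements of a group satisfying $w$, then
$$b^{a^n}\in\langle b,b^a,\dots,b^{a^{n-1}}\rangle,$$
and the same holds with $a^{-1}$ in place of $a$. It follows that the subgroup $\langle b^{a^i}\mid i\in\Z\rangle$ is finitely generated. In particular, $w$ is not a law in $C_p\wr\Z$, so it is a $J$-word.

Suppose that $X$ is a finitely generated group satisfying $w$ and that $X/Y$ is an infinite cyclic quotient. We can write $X=\langle a,b_1,\dots,b_r\rangle$ with all $b_j$ in $Y$. Then $Y$ is generated by the conjugates $b_j^{a^i}$, so it is finitely generated.

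Now let $\Gamma$ be a finitely generated locally graded group satisfying $w$, and let $R$ be its finite residual. By Lemma \ref{dichotomy} the group $\Gamma/R$ is virtually nilpotent. So it has a subgroup of finite index possessing a finite series with infinite cyclic factors. Repeated use of the previous paragraph shows that $R$ is finitely generated. If $R\neq1$, then $R$ has a proper subgroup of finite index, and hence a proper characteristic subgroup $R_1$ of finite index. The group $\Gamma/R_1$ is virtually nilpotent and therefore residually finite, contrary to the definition of $R$. Thus $R=1$ and $\Gamma$ is virtually nilpotent. The theorem follows from Proposition \ref{criterion} and Lemma \ref{baire}.
\end{proof}

\section{Proof of Theorem 1.2}

Until the end of the proof of Theorem \ref{monic} we fix a monic word $w$ and an element $v(y_0,\dots,y_m)$ of $w(F(x,y))$ in which $y_m$ has exponent sum $1$. Conjugating by $x$ if necessary, we can assume that $m\geq1$. For all elements $a,b$ of a group satisfying $w$ we have
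\begin{equation}\label{relation}
v(b,b^a,\dots,b^{a^m})=1\qquad\text{and}\qquad v(1,\dots,1,b)=b.
\end{equation}
The first equality fails for the standard generators of $C_p\wr\Z$, so $w$ is a $J$-word.

We will verify the hypothesis of Proposition \ref{criterion}. For certain laws, including the semigroup laws, this was done by Burns and Medvedev \cite{bm}. In our situation the letter $y_m$ may occur in $v$ many times, and the argument of the previous section no longer shows that the finite residual is finitely generated. We use normal generation instead. For a subset $S$ and an element $a$ of a group, put
$$S(a,n)=\{s^{a^i}\mid s\in S,\ |i|\leq n\}.$$

\begin{lemma}\label{window}
Let $\Gamma$ be a group satisfying $w$. Let $a\in\Gamma$, $S\subseteq\Gamma$ and $n\geq m$. If $E$ is a subgroup containing $S(a,n)$, then $\langle S(a,n)^E\rangle=\langle S(a,m)^E\rangle$.
\end{lemma}

\begin{proof}
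Put $M=\langle S(a,m)^E\rangle$. Let $s\in S$ and $m<i\leq n$, and assume by induction that $s^{a^j}\in M$ for $0\leq j<i$. All arguments in the equality $v(s^{a^{i-m}},\dots,s^{a^i})=1$ belong to $E$, and all but the last are known to belong to $M$. Reading the equality in $E/M$ and using \eqref{relation}, we obtain $s^{a^i}\in M$. For negative $i$, replace $a$ by $a^{-1}$.
\end{proof}

\begin{lemma}\label{kernel}
Let $D$ be a finitely generated group satisfying $w$. Let $R\leq Y$ be normal subgroups of $D$ such that $D/R$ is polycyclic and $D/Y$ is infinite cyclic, generated by $aY$. Suppose that $R=\langle S^D\rangle$ for a finite set $S$, and put $S_1=S(a,m)$. Then every finite subset of $Y$ lies in a finitely generated subgroup $E\leq Y$ such that $S_1\subseteq E$ and $E\cap R=\langle S_1^E\rangle$.
\end{lemma}

\begin{proof}
Since $D=\langle a\rangle Y$, the subgroup $R$ is the normal closure in $Y$ of the union of the sets $S(a,n)$. Lemma \ref{window} gives
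\begin{equation}\label{inY}
R=\langle S_1^Y\rangle.
\end{equation}

Choose a finite set $A\subseteq Y$ such that $D=\langle a,A\rangle$ and $Y=\langle A\rangle R$. Note that $Y$ is generated by the sets $A^{a^i}$, where $i\in\Z$. The group $\langle A\rangle/(\langle A\rangle\cap R)$ is polycyclic and so finitely presented. We can therefore choose a finite set $Z$, with $S\subseteq Z\subseteq R$, having the following two properties:
\begin{enumerate}
\item[(i)] $\langle A\rangle\cap R$ is the normal closure in $\langle A\rangle$ of a subset of $Z$;
\item[(ii)] $A^a$ and $A^{a^{-1}}$ are contained in $\langle A\rangle Z$.
\end{enumerate}
For $n\geq m$ set
$$E_n=\langle A,Z(a,n)\rangle\qquad\text{and}\qquad M_n=\langle Z(a,n)^{E_n}\rangle.$$
The subgroups $E_n$ form an ascending chain in $Y$. Their union contains $A$ and, by (ii), is invariant under conjugation by $a^{\pm1}$. Hence the union is $Y$.

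We have $E_n=\langle A\rangle M_n$ and $M_n\leq R$. Using (i) and then Lemma \ref{window}, we obtain
$$E_n\cap R=(\langle A\rangle\cap R)M_n=M_n=\langle Z(a,m)^{E_n}\rangle.$$
The finite subset $Z(a,m)$ of $R$ does not depend on $n$. By \eqref{inY} it is contained in $\langle S_1^{E_n}\rangle$ for all sufficiently large $n$. For such $n$ we have $E_n\cap R=\langle S_1^{E_n}\rangle$, and the lemma follows.
\end{proof}

The set $S_1$ in Lemma \ref{kernel} depends only on $S$ and $a$, and not on $D$. This allows us to iterate the lemma.

\begin{lemma}\label{local}
Let $\Gamma$ be a finitely generated group satisfying $w$, and let $R$ be a normal subgroup such that $\Gamma/R$ is torsion-free nilpotent. There is a finite set $S\subseteq R$ with the following property: every finite subset of $R$ lies in a finitely generated subgroup $D\leq R$ such that $S\subseteq D$ and $D=\langle S^D\rangle$.
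\end{lemma}

\begin{proof}
Take a normal series $\Gamma=X_0>X_1>\dots>X_h=R$ in which each factor $X_j/X_{j+1}$ is infinite cyclic, generated by the image of an element $a_j$. As $\Gamma/R$ is finitely presented, $R=\langle S_0^\Gamma\rangle$ for a finite set $S_0$. Define $S_{j+1}=S_j(a_j,m)$.

We show by induction on $j$ that every finite subset of $X_j$ lies in a finitely generated subgroup $D\leq X_j$ such that $S_j\subseteq D$ and $D\cap R=\langle S_j^D\rangle$. For $j=0$ take $D=\Gamma$. Assume the statement for some $j<h$, and let $B$ be a finite subset of $X_{j+1}$. Choose such a subgroup $D\leq X_j$ containing $B\cup\{a_j\}$. Lemma \ref{kernel}, applied to $D$ and its normal subgroups $D\cap R$ and $D\cap X_{j+1}$, provides the required subgroup of $X_{j+1}$ containing $B$. The case $j=h$ is the lemma, with $S=S_h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{monic}]
Let $\Gamma$ be a finitely generated locally graded group satisfying $w$. By Proposition \ref{criterion} and Lemma \ref{baire} it suffices to show that $\Gamma$ is virtually nilpotent. Let $R$ be the finite residual of $\Gamma$. Lemma \ref{dichotomy} says that $\Gamma/R$ is virtually nilpotent, so we need to prove that $R=1$. Passing to a subgroup of finite index does not change $R$, and we can assume that $\Gamma/R$ is torsion-free nilpotent.

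Finitely generated abelian-by-nilpotent groups are residually finite, by a theorem of Hall \cite{hall}. Applying this to $\Gamma/R'$, we see that $R$ is perfect.

Next we show that $R$ has no nontrivial finite quotients. Otherwise $R$ has a normal subgroup $M$ such that $R/M$ is a nonabelian finite simple group. If $M$ had only finitely many conjugates in $\Gamma$, the quotient of $\Gamma$ by their intersection would be finite-by-nilpotent and hence residually finite, which is impossible. So the normalizer $N_\Gamma(M)$, which contains $R$, has infinite index. In a finitely generated nilpotent group, a subgroup containing a positive power of every element has finite index. Therefore there is $a\in\Gamma$ no positive power of which normalizes $M$. The subgroups $M_i=M^{a^{-i}}$, where $0\leq i\leq m$, are distinct normal subgroups of $R$ with nonabelian simple quotients. It follows that $R$ maps onto the direct product of the groups $R/M_i$. Choose
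$$b\in(M_0\cap\dots\cap M_{m-1})\setminus M_m.$$
Then $b,b^a,\dots,b^{a^{m-1}}$ belong to $M$, while $b^{a^m}\in R\setminus M$. This contradicts \eqref{relation}, read in $R/M$.

Suppose now that $R\neq1$, and let $S$ be the set given by Lemma \ref{local}. The countable group $R$ is the union of a chain $D_1\leq D_2\leq\cdots$ of nontrivial finitely generated subgroups such that $S\subseteq D_i$ and $D_i=\langle S^{D_i}\rangle$. Since $R$ is perfect and $S$ is finite, we can assume that $S\subseteq D_1'$. Then every $D_i$ is perfect. As $\Gamma$ is locally graded, $D_i$ maps onto a finite simple group, which is nonabelian and satisfies $w$. By Lemma \ref{simple} the order of this simple group is at most $t$, where $t$ does not depend on $i$. Thus $D_i$ has a nontrivial homomorphism to the symmetric group $\mathrm{Sym}(t)$. Such a homomorphism cannot be trivial on $S$, because $S$ generates $D_i$ as a normal subgroup.

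Let $\Phi_i$ be the set of homomorphisms $D_i\to\mathrm{Sym}(t)$ that are not trivial on $S$. These sets are finite and nonempty, and they form an inverse system under restriction. An element of the inverse limit is a nontrivial homomorphism from $R$ to $\mathrm{Sym}(t)$. We have shown that there is none. Hence $R=1$, as required.
\end{proof}

We finish by justifying the examples given in the introduction. A word is positive if it involves no inverses of the variables.

\begin{lemma}\label{examples}
The following words are monic:
\begin{enumerate}
\item[(a)] the non-commutator words;
\item[(b)] the words $u_1^{-1}u_2$, where $u_1$ and $u_2$ are distinct positive words;
\item[(c)] the iterated commutators that do not belong to $F''$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n\in\Z$ let $Y_n=\langle y_i\mid i\leq n\rangle\leq F(x,y)$, and let $\epsilon_n\colon Y_n\to\Z$ be the homomorphism giving the exponent sum of $y_n$. Say that $u$ has height $n$ if $u\in Y_n$ and $\epsilon_n(u)=\pm1$. Verbal subgroups are closed under inversion and under conjugation by powers of $x$. So a word $w$ is monic as soon as $w(F(x,y))$ contains an element that has a height.

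For an integer $e\neq0$ we have $(xy)^e=x^eh_e$, where
$$h_e=y_{e-1}\cdots y_1y_0\ \text{ if } e>0,\qquad h_e=y_e^{-1}y_{e+1}^{-1}\cdots y_{-1}^{-1}\ \text{ if } e<0.$$
Thus $h_e$ has height $e^+-1$, where $e^+=\max\{e,0\}$.

(a) If some variable has exponent sum $e\neq0$ in $w$, then every $e$th power is a $w$-value. Hence $h_e=x^{-e}(xy)^e$ belongs to $w(F(x,y))$.

(b) By (a) we can assume that $u_1$ and $u_2$ have the same length. After cancelling their common prefix, they have length $l\geq1$ and begin with different variables. Substitute $xy$ for the first variable of $u_2$ and $x$ for all the others. Then $u_j$ becomes $x^lg_j$, where $g_j$ is the product of the letters $y_{l-r}$ over the positions $r$ at which the chosen variable occurs in $u_j$. So $g_1\in Y_{l-2}$, while $g_2$ has height $l-1$. The value $g_1^{-1}g_2$ of $u_1^{-1}u_2$ therefore has height $l-1$.

(c) By (a) we can assume that $w$ is not a power of a variable. Since $w\notin F''$, each commutator formed in the construction of $w$ has at least one entry that is a power of a variable. Hence there are words $u_1,\dots,u_r=w$ such that $u_1=[x_i^p,x_j^q]$, with $i\neq j$ and $pq\neq0$, and each $u_{l+1}$ has the form $[u_l,z^e]^{\pm1}$ for a variable $z$ and an integer $e\neq0$. Substitute $xy$ for $x_i$ and $x$ for all the other variables. Then each $z^e$ becomes $x^eh$ with $h\in\{1,h_e\}$, and $u_1$ becomes $[x^ph_p,x^q]=[h_p,x^q]$.

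The height of $h_p$ is at least $-1$. So it is enough to show that if $u$ has height $n\geq-1$ and $h\in\{1,h_e\}$, then
$$[u,x^eh]=u^{-1}(u^{x^e})^h$$
has height $n'=n+e^+$. The elements $u$, $u^{x^e}$ and $h$ all lie in $Y_{n'}$, and so
$$\epsilon_{n'}([u,x^eh])=\epsilon_{n'}(u^{x^e})-\epsilon_{n'}(u).$$
One of the two terms on the right is $\pm1$ and the other is $0$. The result follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{classification}]
If $w\notin F''$, apply Lemma \ref{examples}(c) and Theorem \ref{monic}. If $1\neq w\in F''$, then the theorem of Jaikin-Zapirain \cite{jaikin} quoted in the introduction provides, for every prime $p$, a finitely generated pro-$p$ group $G$ in which $w(G)$ is not closed.
\end{proof}

\end{document}
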